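# The Borel monadic theory of the binary tree is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shelah conjectured in 1975 that Rabin's tree theorem remains true when one also allows quantification over Borel sets of infinite branches. We disprove this conjecture. One existential Borel quantifier already gives undecidability. Moreover, Rabin's theorem is optimal: adding a predicate for any Borel set that is not a Boolean combination of $F_\sigma$ sets gives an undecidable theory. We also reduce the second-order arithmetic of the Cohen extension to the Borel monadic theory, and we give an explicit counterexample to the finite-memory determinacy conjecture of Bojańczyk, Casares, Manthe and Parys.

## 1. Introduction

Let $\mathfrak T=(2^{\le\omega},\preceq,\le_{\rm lex})$ be the set of finite and infinite binary words, with the prefix and lexicographic orders. Finite words are *nodes* and infinite words are *branches*.

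For a family $\Gamma$ of subsets of $2^\omega$, let $\mathrm{Th}(\Gamma)$ be the theory of $\mathfrak T$ with quantifiers over nodes, branches, arbitrary sets of nodes, and sets of branches belonging to $\Gamma$. Thus $\mathrm{Th}(\mathrm{Borel})$ is the Borel monadic theory of the tree. A formula is *basic* if it has no quantifiers over sets of branches. It may have free variables for such sets.

Let $\mathcal B_n$ be the family of Boolean combinations of at most $n$ $F_\sigma$ subsets of $2^\omega$, and let $\mathcal B_\omega=\bigcup_n\mathcal B_n$.

### Previous results

Rabin [14] proved that S2S, the monadic theory of the nodes alone, is decidable. The $F_\sigma$ sets are exactly the sets of the form $\{x: x\text{ has finitely many prefixes in }Y\}$, where $Y$ is a set of nodes. Hence $\mathrm{Th}(\mathcal B_n)$ is decidable, uniformly in $n$.

With unrestricted set quantifiers, the monadic theory of $(\mathbb R,<)$ is undecidable, and hence so is that of $\mathfrak T$. Shelah [15] proved this under the continuum hypothesis, and Gurevich and Shelah [9] proved it in ZFC. These proofs use sets built by transfinite recursion. Under $V=L$, projective sets suffice [15, 2].

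Shelah conjectured that restricting to Borel sets restores decidability, both for $\mathfrak T$ and for $(\mathbb R,<)$. These are Conjectures 7A and 7B of [15]; see also [8, p. 503].

For linear orders, the known results are positive.

* Carton, Colcombet and Puppis [5, §6.2] proved that quantification over the Dedekind completion of a countable linear order defines no new properties of subsets of that order.
* Manthe [12] proved Conjecture 7B. He also showed that, on the real line, Boolean combinations of $F_\sigma$ sets form an elementary substructure of the Borel sets.

For the tree, Bojańczyk, Casares, Manthe and Parys [1] showed that Conjecture 7A follows from a conjecture on finite-memory determinacy, and proved special cases of the latter. They also report a 2025 announcement by Džamonja of a proof of both of Shelah's conjectures, whose correctness they could not confirm. Theorem A below contradicts the part of that announcement concerning 7A.

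### New results

All Turing machines are deterministic and start on a blank tape. They accept, reject, or run forever.

**Theorem A.** *From a Turing machine $M$ one can compute a basic formula $\varphi_M(D)$ such that:*

1. *if $M$ accepts, then $\varphi_M(D)$ holds for some $\omega$-regular language $D\in\mathcal B_\omega$;*
2. *if $M$ rejects, then $\varphi_M(D)$ fails for every $D\subseteq 2^\omega$.*

*Consequently, $\mathrm{Th}(\Gamma)$ is undecidable whenever $\Gamma$ contains all $\omega$-regular languages. In particular, Shelah's Conjecture 7A is false.*

Thus the theory of a Borel class $\mathbf\Sigma^0_\alpha$, $\mathbf\Pi^0_\alpha$ or $\mathbf\Delta^0_\alpha$ is decidable exactly when $\alpha\le2$. The next theorem requires no closure properties of $\Gamma$.

**Theorem B.** *Let $\Gamma$ be a family of Borel sets that is not contained in any $\mathcal B_n$. It is undecidable whether a given basic formula $\varphi(D)$ holds for some $D\in\Gamma$. In particular, S2S extended by a predicate for any single Borel set of branches outside $\mathcal B_\omega$ is undecidable.*

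So a family of Borel sets is contained in a family of Borel sets with decidable theory if and only if it is contained in some $\mathcal B_n$. This is precisely the case covered by Rabin's theorem.

**Theorem C.** *There is a computable map $\theta\mapsto\theta^\sharp$ on sentences of second-order arithmetic such that, whenever $\Gamma\supseteq\mathbf\Sigma^0_3$,*
$$\theta^\sharp\in\mathrm{Th}(\Gamma)\iff\text{Cohen forcing forces }\theta .$$

Gurevich and Shelah [10] obtained this lower bound for the real line with unrestricted quantifiers. It follows from Theorem C that true arithmetic reduces to $\mathrm{Th}(\mathrm{Borel})$. It also follows that the theorem of Carton, Colcombet and Puppis fails for trees: Borel sets of branches "in the background" define non-regular tree languages.

**Theorem D.** *There is a Muller–Borel game, in the sense of [1], which Eve wins but cannot win with finite memory.*

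The conjecture in [1] asserts that finite memory suffices in these games, with a computable bound. Theorem D refutes it even without the bound.

### The idea

The binary tree contains a definable copy of the tree $\omega^*$. There, a set of nodes can choose a number $h(v)$ at every node $v$, and the operation $h\mapsto h+1$ is definable. To obtain a grid, one would like to say that $h$ is constant. A similar goal underlies the undecidability proofs for MSO+U and MSO+$\nabla$ [4, 3].

We give a property of $h$, expressed using a set of branches. For a suitable set of branches, the property is preserved by $h\mapsto h+1$ and forces $h$, possibly truncated, to be constant on a large subtree. Our formula does not describe the intended set of branches. It asserts that the property holds for $0$ and is preserved by successor. Whichever set witnesses this, ordinary induction shows that every constant function has the property.

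## 2. Conventions

Code a letter $l\in\omega$ by $0^l1$. This identifies $\omega^*$ with the binary words that are empty or end in $1$, and $\omega^\omega$ with the branches containing infinitely many $1$s. The following are definable by basic formulas:

* the prefix and child relations of $\omega^*$;
* the order $v0,v1,v2,\dots$ on the children of a node $v$;
* the parity of the last letter of a node.

A function $h:\omega^*\to\omega$ is coded by the set $\{v\,h(v):v\in\omega^*\}$, which contains exactly one child of each node. Basic formulas can therefore quantify over such functions. They can define the zero function and the pointwise successor $h+1$, and can compare $h(v)$ with the last letter of a child of $v$. A number $j$ also denotes the constant function with value $j$. Labellings of nodes by a finite alphabet are coded by tuples of sets.

Let $\Lambda$ be $2$ or $\omega$. An *embedding* is a map $e:\Lambda^*\to\Lambda^*$ such that
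$$e(s)\,l\preceq e(sl)\qquad(s\in\Lambda^*,\ l\in\Lambda).$$
It induces a map on branches, $\hat e(x)=\bigcup_n e(x{\restriction}n)$. The range of an embedding is called a *copy*.

A set $X\subseteq\Lambda^*$ is a copy if and only if it has a $\preceq$-least element and, for all $v\in X$ and $l\in\Lambda$, the set $\{w\in X:vl\preceq w\}$ has a $\preceq$-least element. Being a copy is therefore definable by a basic formula. A copy $X$ determines its embedding $e$, and the range of $\hat e$ consists of the branches with infinitely many prefixes in $X$.

## 3. The key lemma

Let $h:\omega^*\to\omega$. The edge from $v$ to $vl$ is *legal* for $h$ if $l\ge h(v)$, and *tight* if $l=h(v)$. Let $R(u,h)$ be the set of nodes reachable from $u$ by legal edges, including $u$ itself. For a constant $j$,
$$R(u,j)=u\,\{j,j+1,\dots\}^*.$$

A *test* for $(u,h)$ is a branch $x\in\omega^\omega$ through $u$ such that all its edges after $u$ are legal and infinitely many are tight. Define the basic formula
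$$\mathrm{Hom}(u,h;D_0,D_1):\quad\text{all tests for }(u,h)\text{ lie in }D_0,\text{ or all lie in }D_1 .$$

For $1\le m\le\omega$ and $i\in\{0,1\}$, put
$$P_i^m=\{x\in\omega^\omega:\ \min(m,\liminf_n x_n)\text{ is finite and congruent to }i\bmod 2\}.$$
The sets $P^m_0$ and $P^m_1$ are disjoint. If $m$ is finite, they partition $\omega^\omega$, and their binary codes are $\omega$-regular and belong to $\mathcal B_\omega$. The case $m=\omega$ is a parity condition with infinitely many priorities, as studied in [7].

**Lemma 1.** *Suppose that $\mathrm{Hom}(u,h;P^m_0,P^m_1)$ holds. Then there are $v\in R(u,h)$ and a finite $j\le m$ such that*
$$\min(h(w),m)=j\quad\text{for all }w\in R(v,h+1).\tag{1}$$
*Moreover, $\mathrm{Hom}(v,h+1;P_0^m,P_1^m)$ holds.*

*Proof.* We first show that (1) implies the last assertion. If $j<m$, then every test for $(v,h+1)$ has liminf exactly $j+1$. If $j=m$, then $m$ is finite and every such test has liminf greater than $m$. In either case all tests lie in the same set $P_i^m$.

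To find $v$ and $j$, we construct nodes $w_0,w_1,\dots$ in $R(u,h)$ such that $h\ge j$ throughout $R(w_j,h)$. Put $w_0=u$, and suppose that $w_j$ has been constructed.

* If $j=m$, then (1) holds with $v=w_j$, and we are done.
* If $j<m$ and there is $w\in R(w_j,h)$ such that $h\ge j+1$ throughout $R(w,h)$, put $w_{j+1}=w\,h(w)$.
* Otherwise, stop.

If the construction continued forever, then $m=\omega$ and $\bigcup_jw_j$ would be a test for $(u,h)$. Its letters after $w_j$ would all be at least $j$, so its liminf would be infinite. It would lie in neither $P^\omega_0$ nor $P^\omega_1$, contrary to the hypothesis.

We may therefore assume that the construction stops at some $j<m$. Put $R=R(w_j,h)$. Then $h\ge j$ on $R$, and from every node of $R$ a legal path leads to a node where $h=j$. On a shortest such path, every node before the last has $h\ge j+1$. Hence:

**(a)** From every node of $R$, a legal path using only letters $\ge j+1$ leads to a node where $h=j$.

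Suppose, for a contradiction, that (1) fails for this $j$ and every $v\in R$. Then each set $R(v,h+1)$ with $v\in R$ contains a node where $h\ne j$. Since $h\ge j$ on $R$, we obtain:

**(b)** From every node of $R$, a legal path using only letters $\ge j+1$ leads to a node where $h\ge j+1$.

We now build two tests for $(u,h)$, both passing through $w_j$.

For the first, repeatedly follow a path given by (a) and then take the tight edge, whose letter is $j$. The resulting test has liminf $j$.

For the second, repeat the following four steps:

1. follow a path given by (a);
2. take the edge with letter $j+1$, which is legal there;
3. follow a path given by (b);
4. take the tight edge, whose letter is at least $j+1$.

All letters used are at least $j+1$, and $j+1$ is used infinitely often. The resulting test has liminf $j+1$.

Since $j+1\le m$, one of the two tests lies in $P^m_0$ and the other in $P^m_1$. These sets are disjoint, so this contradicts the hypothesis. ∎

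## 4. Undecidability

Let $M$ be a machine with a one-way infinite tape. Represent its configurations in the usual way as sequences in $\Sigma^\omega$, where $\Sigma$ is finite and the control state is recorded in the scanned cell. Halting configurations are repeated forever. Let $\square$ denote an unscanned blank cell.

The computation $c_0,c_1,\dots$ of $M$ begins with a configuration of the form $c_0=s\square\square\cdots$ and obeys a local rule
$$c_{t+1}(b)=\delta\big(c_t(b-1),c_t(b),c_t(b+1)\big),\qquad \delta(\square,\square,\square)=\square .$$
Position $-1$ of any sequence is read as $\square$. Call a symbol *rejecting* if it contains the rejecting state.

A labelling $\tau:\omega^*\to\Sigma$ assigns to every node $w$ a *row* $\tau_w\in\Sigma^\omega$, given by $\tau_w(b)=\tau(wb)$. Let $\mathrm{Step}(w,h)$ say that, for every odd $l>h(w)$,
$$\tau_{wl}\big(h(wl)\big)=\delta\big(\tau_w(h(w)-1),\ \tau_w(h(w)),\ \tau_w(h(w)+1)\big).\tag{2}$$
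This is a basic formula. Equation (2) compares the label of the chosen child of $wl$ with the labels of the chosen child of $w$ and its neighbouring siblings.

Let $\Phi_M(D_0,D_1)$ assert that there is a labelling $\tau$ satisfying the following conditions, where $\mathrm{Hom}$ has parameters $D_0,D_1$.

* **(I)** No label is rejecting, and $\tau_{wl}=c_0$ for all $w$ and all even $l$.
* **(II)** $\mathrm{Hom}(\varepsilon,0)$ holds.
* **(III)** For all $u$ and $h$ with $\mathrm{Hom}(u,h)$, there is $v\in R(u,h)$ such that $\mathrm{Hom}(v,h+1)$ holds and $\mathrm{Step}(w,h)$ holds for every $w\in R(v,h+1)$.

The formula $\Phi_M$ is basic and is computable from $M$.

**Lemma 2.** *If $\Phi_M(D_0,D_1)$ holds for any sets $D_0,D_1$, then $M$ does not reject.*

*Proof.* Fix a witness $\tau$. Start from (II) and apply (III) successively to the constant functions $0,1,2,\dots$. This gives nodes $u_0=\varepsilon,u_1,u_2,\dots$ such that, for every $j$:

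* $\mathrm{Hom}(u_j,j)$ holds;
* $u_{j+1}\in R(u_j,j)$;
* $\mathrm{Step}(w,j)$ holds for all $w\in R(u_{j+1},j+1)$.

The sets $R(u_j,j)$ decrease with $j$. Hence $\mathrm{Step}(w,j)$ holds for all $w\in R(u_n,n)$ and all $j<n$.

Fix $n$. Choose an even $k\ge n$ and an odd $l\ge n$, and put $z_t=u_n\,k\,l^t\in R(u_n,n)$. By (I), $\tau_{z_0}=c_0$. For every $b<n$, the condition $\mathrm{Step}(z_t,b)$ gives
$$\tau_{z_{t+1}}(b)=\delta\big(\tau_{z_t}(b-1),\tau_{z_t}(b),\tau_{z_t}(b+1)\big).$$
By induction on $t$, we get $\tau_{z_t}(b)=c_t(b)$ whenever $b+t\le n$.

Since $n$ was arbitrary, every symbol in the computation of $M$ occurs as a label. By (I), none of these symbols is rejecting. ∎

**Lemma 3.** *If $M$ does not reject, then $\Phi_M(P_0^\omega,P_1^\omega)$ holds. If $M$ accepts, then $\Phi_M(P_0^m,P_1^m)$ holds for some finite $m$.*

*Proof.* For the first assertion put $m=\omega$. For the second choose a finite $m\ge2$ such that $c_t(b)=\square$ for all $t$ and all $b\ge m-1$.

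Let $t(w)$ be the length of the longest suffix of $w$ consisting of odd letters. Define $\tau$ by $\tau(\varepsilon)=\square$ and $\tau_w=c_{t(w)}$ for every $w$. Then (I) holds. Every test for $(\varepsilon,0)$ has liminf $0$, so (II) holds.

For (III), suppose that $\mathrm{Hom}(u,h)$ holds, and take $v$ and $j$ from Lemma 1. Then $\mathrm{Hom}(v,h+1)$ holds. Let $w\in R(v,h+1)$ and let $l>h(w)$ be odd. Then $wl\in R(v,h+1)$ and $t(wl)=t(w)+1$.

If $j<m$, then $h(w)=h(wl)=j$, so (2) is the local rule at cell $j$. If $j=m$, then $h(w)\ge m$ and $h(wl)\ge m$, so all four symbols in (2) are $\square$. In both cases (2) holds. ∎

**Proof of Theorem A.** Put $\varphi_M(D)=\Phi_M(D,2^\omega\setminus D)$. Lemma 2 gives assertion 2. If $M$ accepts, take a finite $m$ from Lemma 3 and let $D=P_0^m$. Within $\omega^\omega$, the complement of $D$ is $P_1^m$, so assertion 1 holds.

The sets of accepting and rejecting machines are recursively inseparable. If $\Gamma$ contains the $\omega$-regular languages, then $\{M:\exists D\,\varphi_M(D)\in\mathrm{Th}(\Gamma)\}$ separates them. Hence $\mathrm{Th}(\Gamma)$ is undecidable. ∎

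The analogue of Manthe's elementarity theorem also fails.

**Corollary 4.** $\mathrm{Th}(\mathcal B_\omega)\ne\mathrm{Th}(\mathrm{Borel})$.

*Proof.* By Lemmas 2 and 3, $\Phi_M$ has Borel witnesses exactly when $M$ does not reject. This set of machines is not recursively enumerable. The set of machines for which $\Phi_M$ has witnesses in $\mathcal B_\omega$ is recursively enumerable, because $\mathrm{Th}(\mathcal B_n)$ is decidable uniformly in $n$. ∎

**Remarks.** The lexicographic order is not needed for the undecidability of the Borel theory. One can existentially choose one child of each binary node and call it the left child. Any two such choices differ by a tree automorphism, which preserves Borel sets.

The proof of Theorem A uses no axiom of choice. Under ZF + DC + AD, the unrestricted monadic theory of $\mathfrak T$ is therefore undecidable, whereas that of $(\mathbb R,<)$ is decidable [12].

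## 5. Rabin's theorem is optimal

We show that every sufficiently complicated Borel set contains a copy of the witness used in Theorem A. The proof combines the moves of Davis's perfect-set game [6] with a Wadge-style winning condition.

**Lemma 5.** *Let $A\in\mathcal B_n$, and let $D\subseteq2^\omega$ be a Borel set outside $\mathcal B_{n+2}$. Then $A=\hat e^{-1}(D)$ for some embedding $e:2^*\to2^*$.*

*Proof.* Consider the following game. In round $k$, Builder plays a possibly empty word $s_k\in2^*$, and Chooser answers with a bit $b_k$. Put
$$x=b_0b_1b_2\cdots,\qquad y=s_0b_0s_1b_1\cdots .$$
Builder wins if $x\in A\Leftrightarrow y\in D$. The game is Borel, so it is determined by Martin's theorem [13].

Suppose that Builder has a winning strategy. Define $e(b_0\cdots b_{k-1})=s_0b_0\cdots s_{k-1}b_{k-1}s_k$, where the words $s_i$ are given by that strategy. This is the required embedding.

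Suppose instead that Chooser has a winning strategy $\sigma$. Let $p$ be a position consistent with $\sigma$ in which Builder is to move, and let $w_p$ be the word produced so far. Call a branch $y\succ w_p$ *stuck at $p$* if there is no word $s$ with $w_p\,s\,\sigma(p,s)\prec y$.

At most one branch is stuck at $p$. Indeed, after any prefix $w_ps$, its next bit must be $1-\sigma(p,s)$. Hence the set $Z$ of branches that are stuck at some position is countable.

For $y\notin Z$, let Builder always play the shortest $s$ with $w_p\,s\,\sigma(p,s)\prec y$. This gives a play consistent with $\sigma$ that produces $y$. Let $f(y)$ be the sequence of Chooser's bits in this play. The first $k$ rounds depend only on a finite prefix of $y$, so $f:2^\omega\setminus Z\to2^\omega$ is continuous. Since $\sigma$ is winning,
$$D\setminus Z=f^{-1}(2^\omega\setminus A).$$

The preimage under $f$ of an $F_\sigma$ set has the form $F\setminus Z$, where $F$ is $F_\sigma$ in $2^\omega$. Therefore $D\setminus Z=A'\setminus Z$ for some $A'\in\mathcal B_n$. The countable sets $Z$ and $D\cap Z$ are $F_\sigma$, so
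$$D=(A'\setminus Z)\cup(D\cap Z)\in\mathcal B_{n+2},$$
a contradiction. ∎

**Proof of Theorem B.** Let $X\subseteq2^*$ be a copy, with embedding $e$. The maps $e$ and $\hat e$ form an isomorphism from $\mathfrak T$ onto the substructure consisting of $X$ and the branches with infinitely many prefixes in $X$.

Let $\psi_M(D)$ say that, for some copy $X$, the formula $\varphi_M(D)$ holds with all quantifiers restricted to this substructure. Then $\psi_M$ is basic, and
$$\psi_M(D)\iff\varphi_M(\hat e^{-1}(D))\text{ holds for some embedding }e .$$

If $M$ rejects, then no set satisfies $\psi_M$. If $M$ accepts, then $\varphi_M(A)$ holds for some $n$ and some $A\in\mathcal B_n$. Choose $D\in\Gamma\setminus\mathcal B_{n+2}$. By Lemma 5, $\psi_M(D)$ holds. Recursive inseparability completes the proof. ∎

## 6. Second-order arithmetic

Throughout this section, $\Gamma\supseteq\mathbf\Sigma^0_3$. The *cone* at $v\in\omega^*$ is $\{w\in\omega^*:w\succeq v\}$. Call $g:\omega^*\to\omega$ *densely constant* if every cone contains a cone on which $g$ is constant.

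**Lemma 6.** *There is a formula $\mathrm{Con}(g)$, without parameters and independent of $\Gamma$, such that every constant function satisfies $\mathrm{Con}$ and every function satisfying $\mathrm{Con}$ is densely constant.*

*Proof.* For a copy $X\subseteq\omega^*$ with embedding $e$, let $F(h)=F(h;X,D_0,D_1)$ express
$$\exists s\ \ \mathrm{Hom}\big(s,\ h\circ e;\ \hat e^{-1}(D_0),\hat e^{-1}(D_1)\big).$$
This is a basic formula. It says that, for some $u\in X$ and some $i\in\{0,1\}$, the set $D_i$ contains every branch $x\in\omega^\omega$ through $u$ with the following two properties:

* whenever $u\preceq v\in X$ and $vl\prec x$, we have $l\ge h(v)$;
* equality holds for infinitely many such $v$.

Let $\mathrm{Con}(g)$ say that, for every copy $X$ and all $D_0,D_1\in\Gamma$,
$$\Big(F(0)\ \wedge\ \forall h\,\big(F(h)\to F(h+1)\big)\Big)\ \to\ F(g).$$
Every constant function satisfies this formula, by induction.

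Suppose that $g$ is not densely constant. Choose $u$ such that $g$ is nonconstant on every cone inside the cone at $u$. Recursively choose an embedding $e$ with $e(\varepsilon)=u$ and
$$g(e(sl))\ne g(e(s))\qquad\text{for all }s\text{ and }l.\tag{3}$$
This is possible because $g$ is nonconstant on the cone at $e(s)l$.

Let $X$ be the range of $e$, and put $D_i=\hat e(P_i^\omega)$. The set $H_j$ of branches with infinitely many prefixes in $\{vj:v\in X\}$ is $G_\delta$ in $2^\omega$, and
$$D_i=\bigcup_{j\equiv i\ (\mathrm{mod}\ 2)}\Big(H_j\setminus\bigcup_{k<j}H_k\Big).$$
Thus $D_i\in\mathbf\Sigma^0_3\subseteq\Gamma$.

For these parameters $F(0)$ holds, and $F$ is preserved by successor by Lemma 1. If $F(g)$ held, Lemma 1 with $m=\omega$ would show that $g\circ e$ takes the same value at some node and at one of its children. This contradicts (3). Hence $\mathrm{Con}(g)$ fails. ∎

**Proof of Theorem C.** Following Gurevich and Shelah [10], we define the forcing relation inside the monadic theory. We use the standard facts about forcing from [11].

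Present second-order arithmetic as second-order logic over $(\omega,<)$, with relation variables of all positive arities and the connectives $\neg,\wedge,\forall$. Addition and multiplication are definable by their recursion equations. Take $\omega^*$ as the Cohen poset, with longer words being stronger conditions, and write $G\in\omega^\omega$ for the generic branch.

*Names.* A densely constant function $f$ gives a name $\dot f$ for a natural number. Its value is the constant value of $f$ on the cone at a sufficiently long prefix of $G$.

For each arity $k$, a set $S\subseteq\omega^*$ gives a name $\dot S$ for the relation
$$\{\bar a\in\omega^k:\ \exists v\prec G\ \ \forall w\succeq v\ \ w\bar a\in S\}.$$
Every name $\dot Y$ for a $k$-ary relation on $\omega$ is forced to equal one of these names. Indeed, take $S=\{w\bar a:\ w\Vdash\bar a\in\dot Y\}$, and note that a node has at most one decomposition $w\bar a$ with $|\bar a|=k$.

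*Translation.* Let $w\langle f_1,\dots,f_k\rangle$ be the node $w_k$, where $w_0=w$ and $w_i=w_{i-1}\,f_i(w_{i-1})$. This node is definable by a basic formula.

We translate a formula $\theta$ into a formula $\theta^*(u)$, replacing number variables $x_i$ by functions $f_i$ and relation variables $Y$ by sets of nodes $S$. An atomic formula is translated as
$$\forall v\succeq u\ \ \exists v'\succeq v\ \ \forall w\succeq v'\ \ \alpha(w),\tag{4}$$
where $\alpha(w)$ is $f_1(w)<f_2(w)$ for the atom $x_1<x_2$, and is $w\langle f_1,\dots,f_k\rangle\in S$ for the atom $Y(x_1,\dots,x_k)$. The remaining clauses are
$$
\begin{aligned}
(\neg\theta)^*(u)&=\forall v\succeq u\ \neg\theta^*(v),&
(\theta\wedge\eta)^*(u)&=\theta^*(u)\wedge\eta^*(u),\\
(\forall x\,\theta)^*(u)&=\forall f\,\big(\mathrm{Con}(f)\to\theta^*(u)\big),&
(\forall Y\,\theta)^*(u)&=\forall S\ \theta^*(u).
\end{aligned}
$$

*Correctness.* We claim that, for functions satisfying $\mathrm{Con}$ and arbitrary sets of nodes, $\theta^*(u)$ holds exactly when $u$ forces $\theta$ of the corresponding names.

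Consider an atom. On the cone at a sufficiently long prefix of $G$, each $f_i$ has a constant value $a_i$, and there $w\langle f_1,\dots,f_k\rangle=w\bar a$. So the atom is true in the extension exactly when $G$ has a prefix in the set $\{v':\forall w\succeq v'\ \alpha(w)\}$. This set is closed under extension. Hence $u$ forces the atom exactly when (4) holds.

The clauses for $\neg$ and $\wedge$ are the usual forcing clauses. The clause for number quantifiers is correct by Lemma 6: every function satisfying $\mathrm{Con}$ names a number, and every number is named by a constant function. The clause for relation quantifiers is correct because every name for a relation is represented by a set of nodes.

This proves the claim. Put $\theta^\sharp=\theta^*(\varepsilon)$. ∎

**Corollary 7.**

1. *True first-order arithmetic and the set of true $\Pi^1_2$ sentences are many-one reducible to $\mathrm{Th}(\mathrm{Borel})$.*
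2. *If $V=L$, then $\mathrm{Th}(\mathrm{Borel})$ is many-one equivalent to true second-order arithmetic.*
3. *Some sentence of the Borel monadic language is false in $L$ and true in a forcing extension of $L$.*
4. *Some property of sets of nodes is definable using Borel quantifiers but is not definable in S2S. The same holds for unrestricted quantifiers over sets of branches.*

*Proof.* Part 1 follows from Theorem C and Shoenfield absoluteness.

For part 2, if $V=L$ then the reals of $V$ are the constructible reals of the Cohen extension, and these are definable in its second-order arithmetic. Relativizing to them gives one reduction. For the other, replace quantifiers over Borel sets by quantifiers over Borel codes.

For part 3, let $\theta$ say that there are only countably many constructible reals. Cohen forcing preserves $\omega_1$, so $\theta^\sharp$ is false in $L$. It becomes true after $\omega_1^L$ is collapsed.

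For part 4, take $\mathrm{Con}$. It is the only part of the translation that quantifies over sets of branches. If it were equivalent to an S2S formula, substituting that formula would reduce true arithmetic to S2S, contrary to Rabin's theorem. ∎

## 7. A game that requires infinite memory

We recall the definitions from [1]. A *Muller–Borel game* is played by Eve and Adam on a graph with vertex set $2^*\times Q$, where $Q$ is a finite set of states. Each vertex belongs to one player, and every edge moves the first coordinate to a child. The winning condition is a finite Boolean combination of conditions of two kinds: a given state occurs infinitely often, or the branch produced belongs to a given Borel set.

A *finite-memory strategy* updates a finite memory along the edges of a play, and chooses its move from the current vertex and memory state. In particular, it behaves identically after two histories that end in the same vertex with the same memory state.

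### The game

The game is played in rounds, each with three phases.

1. A counter starts at $0$. Eve decides whether to *duck*. Adam then either stops, or increments the counter and the exchange is repeated. The final counter value is the *value* of the round. Eve is *caught* if she has not ducked during the round.
2. Adam decides whether the round is *marked*.
3. Adam decides whether to *ring* a bell.

Eve wins if some round never ends. Otherwise she wins exactly when both of the following hold.

* **(W1)** If the values tend to infinity and there are finitely many rings, then she is caught finitely often.
* **(W2)** If some value occurs in infinitely many marked rounds and there are infinitely many rings, then she is caught in infinitely many marked rounds.

We realize this on $2^*\times Q$ as follows. The state records whose move it is, the current phase, and whether a duck, a mark and a ring have occurred in the current round. After phase 3, a forced move returns to the initial state. Adam's decision to continue or stop appends $0$ or $1$, respectively, and his marking decision appends a bit $\mu$. All other moves append $0$.

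A round of value $j$ thus appends $0^{2j+1}1\mu00$. The vertex reached at the end of a round therefore depends only on the sequence of values and marks. The conditions on values and marks are Borel conditions on the branch. The remaining conditions are Boolean combinations of conditions saying that a state occurs infinitely often. So this is a Muller–Borel game.

### Proof of Theorem D

*Eve wins.* She ducks when the counter equals the number of earlier rings. She is then caught exactly when the value of the round is smaller than that number. This ensures both (W1) and (W2).

*Finite memory does not suffice.* Suppose that Eve has a winning strategy with $N$ memory states. By a *history* we mean a finite sequence of complete rounds consistent with this strategy. It is determined by Adam's values, marks and rings. Whether Eve is caught in a round does not depend on the mark or the ring of that round, since these are chosen later.

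Call a history *clean* if Eve is not caught in any of its marked rounds. Call it *$b$-safe* if she is never caught in any continuation that has no rings and has only values $\ge b$.

**Claim.** For every $b$, every clean history can be extended, by rounds with no rings and with values $\ge b$, to a clean history that is $b'$-safe for some $b'\ge b$.

Suppose this fails for a clean history $p^0$. We construct clean extensions $p^1,p^2,\dots$ of the permitted kind. Given $p^k$, we know that it is not $(b+k)$-safe. Choose a shortest continuation with no rings and with values $\ge b+k$ in which Eve is caught. She is caught only in its last round, and we may make that round unmarked. The result is a clean history $p^{k+1}$.

The limit play has finitely many rings, values tending to infinity, and infinitely many catches. This violates (W1) and proves the claim.

We now maintain a stack
$$(p_0,b_0),\dots,(p_r,b_r),\qquad b_0\le\dots\le b_r,$$
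where the $p_i$ are clean histories with the same sequence of values and marks, and each $p_i$ is $b_i$-safe. The claim, applied to the empty history, provides an initial stack with one entry. Repeat the following two operations forever.

**Push.** Extend a copy of $p_r$ by a marked round of value $b_r$ with a ring. Eve is not caught in this round, because $p_r$ is $b_r$-safe and the ring comes last. Use the claim with $b=b_r$ to extend the result to a clean history $p_{r+1}$ that is $b_{r+1}$-safe for some $b_{r+1}\ge b_r$. Put $(p_{r+1},b_{r+1})$ on the stack.

Then extend each of $p_0,\dots,p_r$ by rounds with the same values and marks as those just added, but with no rings. All these values are at least $b_r$, so each $p_i$ remains clean and $b_i$-safe.

**Return, if possible.** If two histories $p_i,p_k$ with $i<k$ end in the same memory state, choose such a pair. Replace $p_i$ by $p_k$, keep $b_i$, and discard all entries above $i$. We call this a *return to $i$*. The two histories end in the same vertex and memory state, so the new $p_i$ is still $b_i$-safe.

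After each iteration the stack has at most $N$ entries, and an iteration without a return increases its height. So there are infinitely many returns. Let $i$ be the least index to which there are infinitely many returns. Consider the returns to $i$ that occur after the last return to a smaller index, and let $q_0,q_1,\dots$ be the values of $p_i$ immediately after them. From the first of these returns onward, $b_i$ does not change.

Immediately after the return producing $q_n$, entry $i$ is at the top of the stack. The next push therefore creates a history extending $q_n$ by a marked round of value $b_i$ with a ring. Until the next return to $i$, every history above level $i$ extends $q_n$ by this same round, since pushes and returns to higher levels preserve that property. Hence $q_{n+1}$ also extends $q_n$ by this round.

The histories $q_n$ thus converge to a play consistent with Eve's strategy. This play has infinitely many rings and infinitely many marked rounds of value $b_i$. Every $q_n$ is clean, so Eve is never caught in a marked round. This violates (W2), a contradiction. ∎
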